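\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Uniqueness of extremal GK structures]{Uniqueness of extremal generalized K\"ahler structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact K\"ahler manifold two extremal generalized K\"ahler (GK) structures of symplectic type in the same GK class differ by a holomorphic Poisson automorphism. This answers, on such manifolds, the uniqueness question in the Calabi program of V.~Apostolov, J.~Streets and Y.~Ustinovskiy \cite{ASU2}. We also prove that a GK structure of constant scalar curvature minimizes the Mabuchi energy. No symmetry is assumed and the Poisson tensor need not be small. The proof replaces weak geodesics by a construction based on the GK-Ricci flow.
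\end{abstract}
\maketitle

\section{Introduction}

An extremal K\"ahler metric is canonical because it is unique in its K\"ahler class up to automorphisms. In full generality this is a theorem of R.~Berman and B.~Berndtsson \cite{BB}, who also showed that cscK metrics minimize the Mabuchi energy. They proved that this energy is convex along the weak geodesics of X.~X.~Chen \cite{Ch}. These geodesics solve a degenerate Monge-Amp\`ere equation for the K\"ahler potential.

For GK structures of symplectic type, scalar curvature was introduced by L.~Boulanger \cite{Bou} in the toric case and by R.~Goto \cite{Go} in general. Y.~Wang \cite{Wa} expressed Goto's curvature through the biHermitian data and showed that the two notions agree. Apostolov, Streets and Ustinovskiy \cite{ASU2} then formulated a Calabi program in this setting. One fixes a complex structure $J$, a holomorphic Poisson tensor $\Pi$ and a GK class. The program asks for the algebraic obstructions to extremal structures in the class, and for a proof that such structures are unique up to the identity component $\mathrm{Aut}_0(J,\Pi)$ of the Poisson automorphism group. In \cite{ASU2} uniqueness was proved for toric structures, and for structures of constant scalar curvature (cscGK structures) joined by a \emph{smooth} geodesic. Smooth geodesics need not exist even when $\Pi=0$ \cite{LV}. Meanwhile many non-toric cscGK structures have been found \cite{APS}. The difficulty is that a GK class is a nonlinear space without a global potential, so the pluripotential theory behind \cite{BB} is not available.

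Our first goal is to prove the uniqueness statement. We show that \emph{if $(M,J)$ is compact and admits a K\"ahler metric, then any two extremal GK structures in one GK class are related by an element of $\mathrm{Aut}_0(J,\Pi)$} (Thm.~\ref{unique}). Our second goal concerns the Mabuchi energy, which a priori is only a closed 1-form on the class. We show that \emph{if the class contains a cscGK structure, then this form is exact and the cscGK structure is a global minimum of its primitive} (Thm.~\ref{min}). As a consequence, the Donaldson-Futaki invariant of a smooth GK test configuration is nonnegative (Cor.~\ref{DF}).

Our approach uses the GK-Ricci flow twice. A subgeodesic, that is, a path with nonnegative acceleration, can be viewed as a GK structure on the product of $M$ with an elliptic curve. Running the flow there with a large forcing term produces subgeodesics with arbitrarily small acceleration. We then run the flow on $M$ from each point of such a path. This preserves subgeodesics, and the Mabuchi form is the time derivative of the Monge-Amp\`ere energy form, so convexity follows.

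The analytic input is the recent maximal existence theorem of Streets \cite{St}. Several ideas come from K\"ahler geometry. The positivity of the fiberwise flow is due there to Berman \cite{Be}, and Berman and C.~H.~Lu \cite{BL} obtained envelopes from strongly twisted K\"ahler-Ricci flows. T.~Darvas and K.~Zhang \cite{DZ} approximated the Mabuchi energy by other convex functionals. Our last step adapts the perturbation argument of \cite{BB}, which goes back to \cite{BM}.

The sections are arranged as follows. \S~\ref{basics} describes GK classes through Poisson brackets. In \S~\ref{scalar} we extend the toric formula of \cite{Wa} to arbitrary holomorphic coordinates and split off the entropy from the Mabuchi form. \S~\ref{flow} treats families of GK-Ricci flows, and \S~\ref{geod} constructs approximate geodesics. The main theorems are proved in \S~\ref{main}.

\section{Basics of GK structures of symplectic type}\label{basics}

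Throughout, $(M,J)$ is a compact connected complex manifold of dimension $n$ with a K\"ahler form $\chi$. Repeated indices are summed.

\subsection{Poisson brackets}
By a \emph{GK structure} we mean one of symplectic type: a symplectic form $\omega$ taming $J_+=J$ such that $J_-=-\omega^{-1}J^*\omega$ is integrable. Let $\nu$ be the probability measure proportional to $\omega^n$. For complex functions put
\[\iota_{X_u}\omega=du,\qquad [u,v]=\I X_vu,\]
so that $\overline{[u,v]}=[\bar v,\bar u]$. In $J$-holomorphic coordinates $z^i$ let
\[A^{i\bar j}=[z^i,\bar z^j],\qquad \Pi^{ij}=[z^i,z^j],\qquad D^i=[z^i,\cdot\,]=A^{i\bar j}\partial_{\bar j}+\Pi^{ij}\partial_j.\]
The conjugate of $D^j$ is $\bar D^j=[\,\cdot,\bar z^j]$. The $D^i$ preserve $\nu$ and span $T^{0,1}_-$. Hence $J_-$ is integrable exactly when $\Pi$ is holomorphic. Up to a constant, $\Pi$ is Hitchin's Poisson tensor.

Write $\omega^{1,1}=\I g_{p\bar j}dz^p\wedge d\bar z^j$ and $\omega^{2,0}=\frac{\I}{2}b_{pk}dz^p\wedge dz^k$. Since $\iota_{D^i}\omega=-\I dz^i$,
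\begin{equation}\label{inv}g_{p\bar j}A^{i\bar j}+b_{pk}\Pi^{ik}=\delta^i_p.\end{equation}
The bracket and $\omega$ define mutually inverse Hermitian matrices with diagonal blocks $(A,-\bar A)$ and $(g,-\bar g)$. By taking Schur complements we see that taming is equivalent to $A>0$, and that the density of $\nu$ is a constant times $(\det g\det H)^{1/2}$. Here $H$ is defined by $H_{i\bar j}A^{k\bar j}=\delta_i^k$. The Jacobi identity gives
\begin{equation}\label{jac}D^iA^{k\bar l}-D^kA^{i\bar l}=\partial_m\Pi^{ik}A^{m\bar l},\qquad D^i\bar D^j-\bar D^jD^i=[\,\cdot,A^{i\bar j}].\end{equation}
We shall use the notation
\[\Delta=H_{i\bar j}(D^i\bar D^j+\bar D^jD^i),\qquad \mathfrak v^i=\partial_k\Pi^{ik},\qquad \langle u,v\rangle=H_{k\bar j}\bar D^ju\,\overline{\bar D^kv}-[u,\bar v].\]
The elliptic operator $\Delta$ and $\mathfrak v$ depend on the chart. The Hermitian form $\langle u,v\rangle$ vanishes when $du$ is of type $(1,0)$, and $\langle u,u\rangle>0$ when $du\neq0$ is of type $(0,1)$. So it is a positive definite form in $\bar\partial u$ and $\bar\partial v$.

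\subsection{GK classes}
A \emph{path} is a smooth family $\omega_t$ of GK structures with $\Pi$ and $[\omega_t]$ fixed. A \emph{GK class} is a path component. For a real function $h$ let $Y_h=-JX_h$, so that $Y_hz^i=-D^ih$. By \cite{Gu} and \cite[\S 2]{ASU2}, every path satisfies
\begin{equation}\label{ham}\partial_t\omega=dd^c_-h=-L_{Y_h}\omega\end{equation}
for a smooth family of functions $h$, its \emph{Hamiltonian}. Conversely, every function is the Hamiltonian of a short path, which inherits the symmetries of the data. The \emph{length} of a path is $\int\sup|h|\,dt$.

We have $Y_hh=-|Y_h|^2$, where $|Y|^2=\omega(Y,JY)$. By integration, $Y_h$ preserves $\omega$ only if $h$ is constant. So the Hamiltonian is unique up to a function of $t$.

The operator $\nabla_t=\partial_t+Y_h$ is a derivation of the bracket and $\frac{d}{dt}\int u\,d\nu=\int\nabla_tu\,d\nu$. The same holds for $D_t=\nabla_t+[\,\cdot,h]$ and its conjugate $\bar D_t=\nabla_t-[\,\cdot,h]$. Note that
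\begin{equation}\label{var}D_tz^i=0,\qquad \nabla_tA^{i\bar j}=-(D^i\bar D^j+\bar D^jD^i)h,\qquad \nabla_t\log\det H=\Delta h.\end{equation}
The function $c=\nabla_th$ is the \emph{acceleration}, and a \emph{subgeodesic} is a path with $c\geq0$.

\begin{lemma}\label{pot}
Let $V$ be a real holomorphic vector field which preserves $\Pi$ and has a zero. For each $\omega$ there is a unique complex function $\ell$, the potential of $V$, with $X_\ell z^i=Vz^i$ and $\int\ell\,d\nu=0$. It satisfies
\[L_{JV}\omega=dd^c_-\re\ell,\qquad L_V\omega=dd^c_-\im\ell,\]
and $D_t\ell=0$ along any path. In particular $\int\ell^2d\nu$ is constant on a GK class.
\end{lemma}
\begin{proof}
Use Eq.~(\ref{ham}) to define $\re\ell$ and $\im\ell$ by the displayed equations. Put $U=V-X_{\re\ell}-JX_{\im\ell}$. Then $U$ and $JU$ preserve $\omega$. Since $M$ is K\"ahler, $\iota_U\omega=\vartheta+\bar\vartheta+du$ with $\vartheta$ a closed holomorphic 1-form. The function $\vartheta(V)$ is constant, hence zero, and $\int\vartheta(X_\ell)d\nu=0$. Thus $\int\omega(U,JU)d\nu=0$ and $U=0$.

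A function killed by all $D^i$ is $J_-$-holomorphic, hence constant. This gives uniqueness. Applying $D_t$ to $[z^i,\ell]=\I Vz^i$ shows that $D_t\ell$ is constant on $M$, and its mean is zero.
\end{proof}

\begin{lemma}\label{mono}
Let $\mu_\omega=\chi^n+\omega\wedge\chi^{n-1}$. Along a subgeodesic,
\[\|\iota_{Y_h}\omega\|_{L^1}^2+\|dh\|_{L^1}^2\leq C\frac{d}{dt}\int h\,\mu_\omega.\]
The norms are those of $\chi$, and $C$ depends only on $\chi$ and a bound for $[\omega]$.
\end{lemma}
\begin{proof}
Let $Y=Y_h$, $p=\iota_Y\omega^{1,1}$ and $p'=\iota_Y\omega-p$. Then $dh=\iota_{JY}\omega=J(p-p')$, where $Jp=-p\circ J$. Also $\partial_th=c+|Y|^2$. Integration by parts gives
\[\frac{d}{dt}\int h\mu_\omega=\int c\,\mu_\omega+\int|Y|^2\chi^n+\int\big(|Y|^2\omega^{1,1}-p\wedge Jp+p'\wedge Jp'\big)\wedge\chi^{n-1}.\]
By the Cauchy-Schwarz inequality $p\wedge Jp\leq|Y|^2\omega^{1,1}$. So the right side controls $\int|Y|^2\chi^n$ and $\|p'\|^2_{L^2}$. The same inequality gives $\|p\|_{L^1}^2\leq C\int|Y|^2\chi^n\int\omega\wedge\chi^{n-1}$.
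\end{proof}

\section{Scalar curvature and the Mabuchi form}\label{scalar}

\subsection{Goto's scalar curvature in holomorphic coordinates}
We recall Goto's definition in the form given in \cite[\S 5.2]{Wa}. Let $\Psi=e^{-\I\omega}$ and $L_\pm=\{X\pm\I\iota_X\omega: X\in T^{0,1}_\pm\}$. The line bundle of pure spinors $\Phi$ annihilated by $L_+\oplus L_-$ has the metric $|\Phi|^2=(\Phi,\bar\Phi)_{Ch}/(\Psi,\bar\Psi)_{Ch}$, defined by the Chevalley pairing. It has a unique unitary generalized connection with $D^\omega_e\Phi=e\cdot d\Phi$ for $e\in L_+\oplus L_-$. Restricting $e$ to tangent vectors gives an ordinary connection, with curvature $\I P_1$. The scalar curvature is $\kappa=2nP_1\wedge\omega^{n-1}/\omega^n$.

\begin{proposition}\label{abreu}
In any holomorphic chart, $\kappa=-2\re\bar D^jD^iH_{i\bar j}$. Equivalently, $\int\Delta u\,d\nu=-\int\kappa u\,d\nu$ for $u$ supported in the chart.
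\end{proposition}
\begin{proof}
The sections $e^i=D^i-dz^i$ form a frame of $L_-$, and $\Phi=e^1\cdots e^n\cdot\Psi$ is a frame of the spinor line. Since $\bar e^j\cdot\Psi=0$ and $(e^i,\bar e^j)=-2A^{i\bar j}$, the norm $|\Phi|^2$ is a constant times $\det A$. Write $D^\omega_e\Phi=\varsigma(e)\Phi$.

If $e=X+\xi$ annihilates $\Phi$ and $d\xi=0$, then $e\cdot d\Phi=L_X\Phi$. From $L_{D^i}e^j=\partial_k\Pi^{ij}e^k$ we get $\varsigma(e^i)=\mathfrak v^i$. The bundle $L_+$ is spanned by sections $X_v+\I dv$ with $[v,z^j]=0$, so $\varsigma=0$ on $L_+$. By unitarity, $\varsigma(e)+\overline{\varsigma(\bar e)}=X\log\det A$ for every $e=X+\xi$.

For real $u$, the section $X_u-\I du$ lies in $L_-\oplus\bar L_+$. Its $L_-$-part is $\I H_{i\bar j}(\bar D^ju)e^i$. Eq.~(\ref{jac}) gives $D^iH_{i\bar j}=H_{i\bar j}(\mathfrak v^i-D^i\log\det A)$. Hence
\[\varsigma(X_u-\I du)=X_u\log\det A+\I(D^iH_{i\bar j})\bar D^ju.\]
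By unitarity, $\im\varsigma(X_u)$ is the imaginary part of this expression. On tangent vectors $P_1=d\im\varsigma$. So for $u$ supported in the chart
\[\int u\kappa\,d\nu=2\int\im\varsigma(X_u)\,d\nu=2\re\int(D^iH_{i\bar j})\bar D^ju\,d\nu,\]
and both claims follow by integration by parts.
\end{proof}

\emph{Remark}. In the toric case, with the notation and coordinates $z^+$ of \cite{Wa}, $A=2\phi_s-\I F$ and $D^i=-\I\partial_{\mu_i}$ on invariant functions. We recover the formula $\kappa=-(\Xi^{-1})_{ij,ij}$ obtained there.

Suppose that $\phi$ are local functions such that $\log\det H+\phi$ is globally defined. Then $\Delta u-2\re(\phi_iD^iu)$ is globally defined for real $u$, and a partition of unity gives
\begin{equation}\label{CT}\int\big(\Delta u-2\re(\phi_iD^iu)\big)d\nu=\int u\,(2A^{i\bar j}\phi_{i\bar j}-\kappa)\,d\nu.\end{equation}
In particular the mean $\bar\kappa$ of $\kappa$ is cohomological. The \emph{Mabuchi form} is
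\[\mm_\omega(h)=\int h(\bar\kappa-\kappa)\,d\nu.\]
It is a closed 1-form on each GK class \cite{ASU2}.

\subsection{Entropy}
For $\omega$ and $\hat\omega$ in the same class define
\[\Ent(\omega|\hat\omega)=\int\big(\hat H_{i\bar j}A^{i\bar j}-n-\log\det(\hat HA)\big)d\nu\geq0.\]
The next lemma is a version of the Chen-Tian formula.

\begin{lemma}\label{ent}
There is a function $q=q(\omega|\hat\omega)$ on $M$ such that along any path
\[\mm(h)=\frac{d}{dt}\Ent(\omega|\hat\omega)+\int hq\,d\nu.\]
Moreover $\int|q|d\nu\leq C$, where $C$ is independent of $\omega$ and locally uniform in $\hat\omega$.
\end{lemma}
\begin{proof}
By Eqs.~(\ref{var}) and (\ref{CT}) with $\phi=-\log\det\hat H$, the logarithmic term has derivative $\int h(2A^{i\bar j}\phi_{i\bar j}-\kappa)d\nu$. For $h$ supported in a chart, the linear term has derivative $2\re\int h\,q'd\nu$, where
\[q'=D^k\big(T_{ki\bar j}A^{i\bar j}-\overline{\Pi^{jl}}\,\partial_{\bar l}\hat H_{k\bar j}\big),\qquad T_{ki\bar j}=\partial_k\hat H_{i\bar j}-\partial_i\hat H_{k\bar j}.\]
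Since $T$ is skew in $k,i$, Eq.~(\ref{jac}) removes the derivatives of $A$. So $q=\bar\kappa-2A^{i\bar j}\phi_{i\bar j}-2\re q'$ is locally a linear combination of $1$, the entries of $A$ and its $2\times2$ minors. The coefficients depend only on $\hat\omega$.

Let $e_k$ be the elementary symmetric functions of $A$ with respect to $\chi$. As $A>0$,
\begin{equation}\label{dom}|q|\leq C(1+e_1+e_2).\end{equation}
Up to constant factors, $\chi\wedge\omega^{n-1}/\omega^n$ is $e_1$, and $\chi^2\wedge\omega^{n-2}/\omega^n$ is $e_2$ plus a multiple of $|\Pi|_\chi^2$. The integrals of these ratios against $\nu$ are cohomological, which gives the bound.
\end{proof}

\begin{lemma}\label{conv}
Let $\hat\omega^j\to\hat\omega$ smoothly, with $\Pi$ fixed. Let $\omega^j$ lie in the class of $\hat\omega^j$, with $\Ent(\omega^j|\hat\omega^j)\to0$. Then in $L^1$
\[\omega^j\to\hat\omega,\qquad\nu^j\to\hat\nu,\qquad q(\omega^j|\hat\omega^j)\nu^j\to(\bar\kappa-\hat\kappa)\hat\nu.\]
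If moreover the potentials $\ell^j$ of a field $V$ are uniformly bounded and $\im\ell^j\to0$ uniformly, then $\ell^j\nu^j\to\hat\ell\hat\nu$ in $L^1$.
\end{lemma}
\begin{proof}
For $\eta>0$, the set $B_\eta=\{|A^j-\hat A|>\eta\}$ has $\nu^j(B_\eta)\to0$. Off this set $\nu^j/\hat\nu=1+O(\eta)$ for large $j$. Hence $\limsup\hat\nu(B_\eta)\leq C\eta$. Since $B_\eta$ grows as $\eta$ decreases, $A^j\to\hat A$ in measure.

By Scheff\'e's lemma the nonnegative densities $\nu^j$, $e_1\nu^j$, $e_2\nu^j$ and $\omega^j\wedge\chi^{n-1}$ converge in $L^1$, because their integrals converge. By Eq.~(\ref{dom}), $q\nu^j$ converges in $L^1$ to $q(\hat\omega|\hat\omega)\hat\nu$. The entropy is minimal at $\hat\omega$, so $q(\hat\omega|\hat\omega)=\bar\kappa-\hat\kappa$. The $(1,1)$-part of $\omega^j$ is dominated by its trace. The $(2,0)$-part is bounded in $L^2$ by $\int(\omega^j)^2\wedge\chi^{n-2}$. Thus $\omega^j\to\hat\omega$ in $L^1$.

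For every GK structure and every smooth $u$ we have $A^{i\bar k}u_{i\bar k}=D^iu_i$, and so
\[\int\ell A^{i\bar k}u_{i\bar k}\,d\nu=-\I\int(Vz^i)u_i\,d\nu.\]
Any weak-$*$ limit of $\ell^j$ therefore satisfies the same identities as $\hat\ell$. The elliptic operator $\hat A^{i\bar k}\partial_i\partial_{\bar k}$ maps onto the functions of $\hat\nu$-mean zero, so this limit is $\hat\ell$. By Lemma~\ref{pot}, $\int(\ell^j)^2d\nu^j\to\int\hat\ell^2d\hat\nu$. Since $\im\ell^j\to0$, the convergence is strong in $L^2(\hat\nu)$.
\end{proof}

\section{The GK-Ricci flow in families}\label{flow}

Let $\rho^B$ be the Bismut-Ricci form of $(g,J)$. The GK-Ricci flow is
\begin{equation}\label{RF}\partial_\sigma\omega=-2\rho^B.\end{equation}
Its $(1,1)$-part is the pluriclosed flow, which is strictly parabolic. Solutions are therefore unique and depend smoothly on their initial data. The flow preserves the GK condition \cite{ST}, the symplectic type \cite[\S 2]{ASU1} and $\Pi$ \cite{GS}. We need the following theorem of Streets.

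\begin{theorem}[{\cite[Thm.~1.1]{St}}]\label{streets}
On a compact K\"ahler manifold, the pluriclosed flow starting from any pluriclosed metric exists smoothly as long as its evolving Aeppli class contains a pluriclosed metric.
\end{theorem}

The Aeppli class of $\omega^{1,1}$ depends only on $[\omega]$. So \emph{if one solution of Eq.~(\ref{RF}) exists on a time interval, then so does every solution with cohomologous initial data}.

\begin{lemma}\label{gauge}
In a holomorphic chart, $2\rho^B=L_W\omega$ for the real vector field $W$ with
\[Wz^i=-D^i\log\det H-2\mathfrak v^i.\]
Put $\nabla_\sigma=\partial_\sigma+W$. Along the flow, $\Box=\nabla_\sigma-\Delta$ is independent of the chart, and
\begin{equation}\label{vol}\frac{d}{d\sigma}\int u\,d\nu=\int\Box u\,d\nu+\mm(u).\end{equation}
\end{lemma}
\begin{proof}
Let $\theta=\theta_kdz^k$ with $\theta_k=g^{p\bar q}(\partial_kg_{p\bar q}-\partial_pg_{k\bar q})$. The Bismut connection on $K^{-1}$ has connection form $\varpi=\partial\log\det g-\theta+\bar\theta$, and $\rho^B=\I d\varpi$. Define $W$ by $\iota_W\omega=\I(2\varpi-d\log\det g)$. Then $2\rho^B=L_W\omega$ and $Wz^i=2\varpi(D^i)-D^i\log\det g$.

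Since $d\omega=0$, we have $g^{p\bar q}\partial_{\bar q}b_{pk}=\theta_k$. Applying $g^{p\bar q}\partial_{\bar q}$ to Eq.~(\ref{inv}) then gives
\[\varpi(D^i)-D^i\log\det g=-\Pi^{ik}\theta_k-A^{i\bar j}g^{p\bar q}\partial_{\bar q}g_{p\bar j}=\partial_{\bar j}A^{i\bar j}.\]
As $D^i$ preserves $\nu$, also $\frac12D^i\log(\det g\det H)+\partial_{\bar j}A^{i\bar j}+\mathfrak v^i=0$. The formula for $W$ follows.

A change of chart with Jacobian $e^f$ adds $[\,\cdot,\bar f-f]$ to $W$. By the last equation in (\ref{var}) it adds the same field to $\Delta$. Finally, for $u$ supported in a chart,
\[\frac{d}{d\sigma}\int u\,\omega^n=\int(\nabla_\sigma u)\omega^n=\int(\Box u-\kappa u)\omega^n\]
by Prop.~\ref{abreu}. A partition of unity and normalization give Eq.~(\ref{vol}).
\end{proof}

For a function $h$ put $Y^i=Y_hz^i$ and $|\bar\partial Y_h|^2=H_{i\bar j}\langle Y^i,Y^j\rangle$. This vanishes identically exactly when $X_h$ is holomorphic.

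\begin{proposition}\label{family}
Run the flow from each point of a path. After adding a function of $(\sigma,t)$ to the Hamiltonian, we have
\[\Box h=0,\qquad\Box c=4|\bar\partial Y_h|^2.\]
In particular, $\sup|h|$ and $\osc h$ do not increase, and subgeodesics remain subgeodesics.
\end{proposition}
\begin{proof}
Let $\psi=\log\det H$. Both $\nabla_\sigma$ and $\nabla_t$ are derivations of the bracket. In their commutator applied to $z^i$ the terms with $\mathfrak v$ cancel, and we get
\[[\nabla_\sigma,\nabla_t]z^i=-[z^i,\nabla_\sigma h-\nabla_t\psi]+[z^i,[\psi,h]].\]
Here $\nabla_\sigma h-\nabla_t\psi=\Box h$, and $[\,\cdot,[\psi,h]]$ is a real Hamiltonian field. The commutator preserves $\omega$, so $Y_{\Box h}$ does too. Hence $\Box h$ is constant on $M$, and we normalize it to be zero. Then
\[\nabla_\sigma c=\nabla_t^2\psi+[h,[\psi,h]]=\re D_t\bar D_t\psi.\]
We have $\bar D_tz^i=2Y^i$, $\bar D_t\bar z^j=0$ and $D_t\bar D_tz^i=-2D^ic$. Therefore
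\[\bar D_tA^{i\bar j}=2\bar D^jY^i,\qquad D_t\bar D_tA^{i\bar j}=-2\bar D^jD^ic+4[Y^i,\overline{Y^j}].\]
Differentiating $\psi=-\log\det A$ twice, we find that along any path
\begin{equation}\label{second}\re D_t\bar D_t\log\det H=\Delta c+4|\bar\partial Y_h|^2.\end{equation}
This is the second equation. The last assertions follow from the maximum principle.
\end{proof}

Eq.~(\ref{vol}) now gives the identity on which the convexity argument rests:
\begin{equation}\label{key}\mm(h)=\partial_\sigma\int h\,d\nu.\end{equation}
Differentiating it in $t$, we recover the Hessian formula of \cite{ASU2},
\begin{equation}\label{hess}\frac{d}{dt}\mm(h)=\mm(c)+4\int|\bar\partial Y_h|^2d\nu.\end{equation}
So the fourth order operator $\mathbb Lh=-\nabla_t\kappa$ satisfies $\int h\,\mathbb Lh\,d\nu=4\int|\bar\partial Y_h|^2d\nu$. It is elliptic, because $h\mapsto\bar\partial D^ih$ has injective symbol. Every $h\in\ker\mathbb L^*$ has $X_h$ holomorphic.

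\section{Approximate geodesics}\label{geod}

\subsection{Subgeodesics as GK structures}
Let $z^0=t+\I y$ with $y\in\mathbb R/\mathbb Z$. Pull $\Pi$ back to the product of $M$ with this cylinder. To a path we associate the closed form
\begin{equation}\label{Om}\Omega=\omega_t-dt\wedge\iota_{Y_h}\omega_t+dh\wedge dy,\end{equation}
where $dh$ is the total differential. The fields $\xi=\partial_t+Y_h$ and $J\xi=\partial_y+X_h$ are $\Omega$-orthogonal to the fibers $M$, and $\Omega(\xi,J\xi)=c$. So if $c>0$, then $\Omega$ is a GK structure with Poisson tensor $\Pi$, and $A^{0\bar0}=2/c$.

Conversely, let $\Omega$ be a $\partial_y$-invariant GK structure with tensor $\Pi$ and $\iota_{\partial_y}\Omega=-dh$. The field $D^0$ is of type $(0,1)$, so the orthogonal complement of the fibers is a complex line. It contains $\partial_y+X_h$, hence also $\partial_t+Y_h$. Thus $\Omega$ has the form (\ref{Om}) for a path with $c>0$.

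The function $z^0$ is $J_-$-holomorphic. For a function $f(t)$, adding $dd^c_-f=f''dt\wedge dy$ to $\Omega$ replaces $h$ by $h+f'$ and $c$ by $c+f''$. It changes neither $\omega_t$ nor $J_-$.

Suppose that $\omega_t$ and $h-at$ have period $2$, for a constant $a$. Then $\Omega$ descends to the compact K\"ahler manifold $N=M\times\mathbb C/(2\mathbb Z+\I\mathbb Z)$. The flow on $N$ preserves the invariance and the class $[\iota_{\partial_y}\Omega]=-a[dt]$, so it preserves the form (\ref{Om}).

If $\Omega_\lambda$ is a path of such structures with Hamiltonian $\zeta$, then $\zeta$ restricts to a Hamiltonian on each fiber. Let $\mathbf Y_\zeta$ be the field in Eq.~(\ref{ham}) on $N$. As $\partial_\lambda+\mathbf Y_\zeta$ preserves $\Omega$ and commutes with $\partial_y$, the function $\partial_\lambda h+\mathbf Y_\zeta h$ is constant on $N$. Also
\[\mathbf Y_\zeta=Y_\zeta-c^{-1}\big((\xi\zeta)\xi+(J\xi\,\zeta)J\xi\big),\qquad\xi h=c,\qquad J\xi\,h=0.\]
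So, after adding to $h$ a function of $\lambda$ which vanishes at $\lambda=0$,
\begin{equation}\label{sym}\nabla_\lambda h=\nabla_t\zeta.\end{equation}

\begin{lemma}\label{schwarz}
Along the flow on $N$ we have $\Box f(t)=-f''/c$ and $\Box\log c\geq0$. After adding a function of $\sigma$ to $h$, also $\Box h=0$.
\end{lemma}
\begin{proof}
Let the indices run from $0$ to $n$, and put $\alpha=A^{0\bar0}=2/c$. Since $\Pi^{0i}=0$, Eq.~(\ref{jac}) gives
\[\nabla_\sigma z^0=H_{i\bar j}D^0A^{i\bar j}=H_{i\bar j}D^iA^{0\bar j}=\Delta z^0.\]
So $\Box t=0$, and $\Box f(t)=-\frac12\alpha f''$.

Next, $\nabla_\sigma\alpha=2\re\bar D^0(H_{i\bar j}D^iA^{0\bar j})$. By Eq.~(\ref{jac}),
\[\bar D^0A^{k\bar l}=\bar D^lA^{k\bar0},\qquad\bar D^0D^iA^{0\bar j}=D^i\bar D^j\alpha+[A^{i\bar0},A^{0\bar j}].\]
It follows that
\[\Box\alpha=-2H_{i\bar j}\langle A^{i\bar0},A^{j\bar0}\rangle\leq-2\langle\alpha,\alpha\rangle/\alpha,\]
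where we used $H_{i\bar j}v^i\overline{v^j}\geq|v^0|^2/\alpha$. Since $\alpha$ is real, $\langle\alpha,\alpha\rangle=H_{i\bar j}D^i\alpha\bar D^j\alpha$. Hence $\Box\log\alpha=\Box\alpha/\alpha+2\langle\alpha,\alpha\rangle/\alpha^2\leq0$.

Finally $\mathbf Y_h=-\partial_t$, so $h$ is the Hamiltonian of the translates of $\Omega$ in $t$. It is multivalued, but $\Box h$ is single-valued, and the proof of Prop.~\ref{family} applies.
\end{proof}

\subsection{The construction}
Fix a path $\omega_t$, $0\leq t\leq1$. Fix also a holomorphic field $V$, possibly zero, which is Hamiltonian for both $\omega_0$ and $\omega_1$. We do not assume that $V$ preserves the rest of the path.

\begin{proposition}\label{approx}
There is a constant $C$ such that for each $\epsilon>0$ there are paths $\omega^*_t$ and $\gamma_t$, $0\leq t\leq1$, in a common GK class with tensor $\Pi$, with the following properties.
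\begin{enumerate}
\item As $\epsilon\to0$, the path $\omega^*_t$ converges smoothly to $\omega_t$.
\item Along $\gamma$ we have $|h|\leq C$, $c\geq0$ and $\int_0^1\!\int c\,d\nu\,dt\leq\epsilon$.
\item For $i=0,1$, a piecewise smooth path of length at most $\epsilon$ joins $\omega^*_i$ to $\gamma_i$. The resulting path from $\omega^*_0$ to $\omega^*_1$ is homotopic to $\omega^*_t$.
\item Along $\gamma$ we have $\osc\re\ell\leq C$ and $\osc\im\ell\leq C\min(t,1-t)+\epsilon$.
\end{enumerate}
The constant $C$ is uniform over compact families of paths.
\end{proposition}
\begin{proof}
\emph{Step 1: the forced flow.} We may assume that $\omega_t$ is constant near the endpoints. Extend it to an even path of period $2$, with periodic Hamiltonian. Add $at$ to the Hamiltonian, with $a$ so large that $c>c_0$ for a constant $c_0>0$. This gives a GK structure on $N$.

Fix a smooth $2$-periodic function $f(t)$ with $0<f\leq1$ on $(0,1)$ and $f=0$ on $[1,2]$. Let $T$ be small, put $\Lambda=T^{-3/2}$, and let $s=T/m$ for a large integer $m$. For $0\leq\lambda\leq\Lambda$ and $0\leq\sigma\leq T$, define $\Omega_\lambda(\sigma)$ by running the flow on $N$ and adding $s\lambda f''dt\wedge dy$ at each time $\sigma=ks$, $1\leq k\leq m$. We call these additions \emph{jumps}.

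The solution $\Omega_0(\sigma)$ has no jumps, and it is smooth on a time interval independent of all choices. Every $\Omega_\lambda(\sigma)$ is cohomologous to it. By Thm.~\ref{streets} the process is well defined as long as $c$ is positive after each jump. On $ks\leq\sigma\leq(k+1)s$ put
\[\underline c=c_0e^{-\sigma-\lambda f}-(\sigma-ks)\lambda f''.\]
As $s\to0$ with $T$ fixed, $(\log\underline c)''=-\lambda f''+O(s)$. So for large $m$ we have $\underline c>0$ and $\partial_\sigma\underline c<(\log\underline c)''$. By Lemma~\ref{schwarz}, $\Box\log\underline c<0\leq\Box\log c$ wherever $c=\underline c$. Moreover $c$ and $\underline c$ have the same jumps. The maximum principle gives $c>\underline c$ throughout. In particular $c\geq c_0/e$ for $t\in[1,2]$.

\emph{Step 2: barriers.} For $0<\delta\leq1/4$ choose a smooth periodic cutoff $0\leq\eta_\delta(t)\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[1+\delta,2-\delta]$. After the $k$-th jump, $ks\,\eta_\delta+C_\delta\sigma^2$ is a supersolution of $\Box$, because $c\geq c_0/e$ where $\eta_\delta''\neq0$.

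Let $\zeta$ be the Hamiltonian of $\lambda\mapsto\Omega_\lambda(\sigma)$. We can normalize it so that it vanishes initially, satisfies $\Box\zeta=0$, and increases by $sf$ at each jump. Hence
\begin{equation}\label{zeta}|\zeta|\leq\sigma\eta_\delta+C_\delta\sigma^2.\end{equation}
The periodic function $h-at$ also satisfies the heat equation, and it jumps by $s\lambda f'$. The same barrier gives $|h-at|\leq C+C\Lambda T^2\leq C$ where $\eta_{1/4}=0$. Since $h$ increases along the flow lines of $\xi$, we get $|h|\leq C$ for $-1/2\leq t\leq3/2$.

The flows of $JV$ and $V$ commute with the whole process. So the Hamiltonians of $L_{JV}\Omega$ and $L_V\Omega$ can be normalized to satisfy the heat equation without jumps. On each fiber they equal $\re\ell$ and $\im\ell$ up to constants. This bounds $\osc\re\ell$.

The second Hamiltonian is initially constant on the fiber $t=0$, and we subtract this constant. Its absolute value is then initially below a smooth periodic function $\varphi(t)$ which equals $C(t+\delta)$ on $[0,1]$. As $\varphi''=0$ there, $\varphi+C_\delta\sigma$ is a supersolution. Arguing in the same way at $t=1$, we get
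\begin{equation}\label{im}\osc_M\im\ell\leq C(\min(t,1-t)+\delta)+C_\delta T\qquad(0\leq t\leq1).\end{equation}

\emph{Step 3: the acceleration becomes small.} Write $\iint u=\int_{-1/2}^{3/2}\int_Mu\,d\nu\,dt$. Then $\iint uc$ is $2a$ times the mean of $u$ on $N$. Consider
\[\mathcal E(\sigma)=\int_0^\Lambda\Big(\iint\zeta c\Big)d\lambda,\qquad\mathcal E(0)=0.\]
Choose $h_*(t)$ with $h_*-at$ periodic and $h_*'$ supported where $\eta_{1/4}=0$. With the normalization of Eq.~(\ref{sym}),
\[\iint\zeta c=\iint\zeta h_*'-\iint(h-h_*)\nabla_t\zeta=\iint\zeta h_*'-\frac12\partial_\lambda\iint(h-h_*)^2.\]
By Eq.~(\ref{zeta}), $\mathcal E(T)\leq C\Lambda T^2+C\leq C$.

Between jumps, apply Eq.~(\ref{key}) on $N$, and then Lemma~\ref{ent} on $N$ with $\hat\omega=\Omega_0(\sigma)$. Since the entropy is nonnegative,
\[\mathcal E'(\sigma)=2a\int_0^\Lambda\mm_{\Omega_\lambda}(\zeta)\,d\lambda\geq-C\Lambda T.\]

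At a jump, $\zeta c$ is replaced by $(\zeta+sf)(c+s\lambda f'')$. By Eq.~(\ref{sym}),
\[\partial_\lambda\iint fc=-\partial_\lambda\iint f'h=\iint f''\zeta.\]
So $\mathcal E$ increases by
\[s\Lambda\iint fc^-+\frac{s^2\Lambda^2}{2}\iint ff''=\frac{s\Lambda}{2}\iint f(c^-+c^+)\geq\frac{s\Lambda}{2}\iint fc^+,\]
where $c^\mp$ are the accelerations before and after the jump for $\lambda=\Lambda$.

Adding these estimates, we get $s\Lambda\sum_k\iint fc^+\leq C$. There are $T/s$ jumps. Hence after one of them, at a time $\sigma_*\leq T$,
\begin{equation}\label{small}\iint fc\leq\frac{C}{\Lambda T}=C\sqrt T\qquad(\lambda=\Lambda).\end{equation}

\emph{Step 4: conclusion.} Let $\omega^*_t$ be the fibers of $\Omega_0(\sigma_*)$ over $[0,1]$. Let $\gamma$ be the fibers of $\Omega_\Lambda(\sigma_*)$ over $[\delta,1-\delta]$, affinely reparametrized. Join $\omega_0^*$ to $\gamma_0$ in three pieces: move $t$ from $0$ to $-\delta$ at $\lambda=0$, move $\lambda$ from $0$ to $\Lambda$, and move $t$ from $-\delta$ to $\delta$. By Step 2 the length is at most $C\delta+C_\delta\sqrt T$. Do the same at the other end. The $(t,\lambda)$-rectangle provides the homotopy.

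Now choose first $\delta$ and then $T$ small. All claims follow from Eqs.~(\ref{im}) and (\ref{small}). The bounds in (2) and (4) depend only on the initial data on $N$, which gives the uniformity.
\end{proof}

\section{Uniqueness of extremal GK structures}\label{main}

\subsection{Convexity of the Mabuchi energy}
The next proposition contains all that we need from a geodesic between $\omega_0$ and $\omega_1$. The functions $h_0$ and $h_1$ play the role of its initial and final velocities.

\begin{proposition}\label{convex}
Let $\omega_t$ and $V$ be as in Prop.~\ref{approx}. Let $\ell_0,\ell_1$ be the potentials of $V$ at the endpoints, and let $\cK$ be the integral of $\mm$ along the path. There are $h_0,h_1\in L^\infty(M)$ such that:
\begin{enumerate}
\item $\mm_{\omega_0}(h_0)\leq\cK\leq\mm_{\omega_1}(h_1)$;
\item $\int h_0\,d\nu_0=\int h_1\,d\nu_1$ and $\int h_0\ell_0\,d\nu_0=\int h_1\ell_1\,d\nu_1$;
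\item for every smooth $(2n-2)$-form $\varphi$,
\[\Big|\int(\omega_1-\omega_0)\wedge\varphi\Big|^2\leq C\sup|d\varphi|^2\Big(\int h_1\mu_{\omega_1}-\int h_0\mu_{\omega_0}\Big).\]
\end{enumerate}
The constant $C$ and the bounds for $h_i$ are uniform over compact families of paths.
\end{proposition}
\begin{proof}
Let $\tau\to0$ and apply Prop.~\ref{approx} with $\epsilon=\tau^4$. Run the flow on $M$ for $0\leq\sigma\leq r=\tau^2$ from every point of the paths and of the homotopy. This is possible by Thm.~\ref{streets}. By Prop.~\ref{family}, the bounds on $h$, on the lengths and on $\ell$ persist, and so does $c\geq0$. The path $\omega^*_t(\sigma)$ converges smoothly to $\omega_t$, uniformly in $\sigma$.

Put $e(\sigma,t)=\int h\,d\nu$ at $\gamma_t(\sigma)$. Then $\partial_te=\int c\,d\nu\geq0$ and $\partial_\sigma e=\mm(h)$. Let $\cK_i(\sigma,t)$ be the integral of $\mm$ from $\omega^*_i(\sigma)$ to $\gamma_t(\sigma)$, first along the short path and then along $\gamma$. Since $\mm$ is closed, $\cK_0-\cK_1\to\cK$ uniformly. Eq.~(\ref{key}) on the short paths gives
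\begin{equation}\label{ends}\Big|\int_0^\sigma\cK_i(\sigma',i)\,d\sigma'\Big|\leq2\epsilon.\end{equation}
Lemma~\ref{ent} gives
\begin{equation}\label{low}\cK_i(\sigma,t)\geq\Ent\big(\gamma_t(\sigma)|\omega^*_i(\sigma)\big)-C(\epsilon+|t-i|).\end{equation}

Denote averages over $\sigma\in[0,r]$ by a bar. Then
\[\overline{\cK}_i''(t)=\frac{\partial_te(r,t)-\partial_te(0,t)}{r}\geq-\frac{\partial_te(0,t)}{r}.\]
The right side has $L^1$ norm at most $\epsilon/r=\tau^2$. So $\overline{\cK}_i$ lies below its chord up to an error $\tau^2$. By Eq.~(\ref{ends}), $\overline{\cK}_i(i)=O(\tau^2)$. Therefore
\begin{equation}\label{chord}
\begin{aligned}
\overline{\cK}_0(t)&\leq t(\cK+o(1))+O(\tau^2),\\
\overline{\cK}_1(t)&\leq(1-t)(-\cK+o(1))+O(\tau^2).
\end{aligned}
\end{equation}

Let $R_i=\{(\sigma,t)\in[0,r]\times[0,1]:|t-i|\leq\tau\}$. By Eqs.~(\ref{low}) and (\ref{chord}), the entropy in Eq.~(\ref{low}) has average $O(\tau)$ over $R_i$. So it is at most $\sqrt\tau$ outside a subset of relative measure $O(\sqrt\tau)$. Lemma~\ref{conv} now shows that, in $L^1$ on average over $R_i$,
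\begin{equation}\label{lim}\gamma\to\omega_i,\qquad\nu\to\nu_i,\qquad q\nu\to(\bar\kappa-\kappa_i)\nu_i,\qquad\ell\nu\to\ell_i\nu_i.\end{equation}
The exceptional subset does not matter, since all four quantities are bounded in $L^1$. Passing to a subsequence, let $h_i$ be the weak-$*$ limit of the averages of $h$ over $R_i$.

By Lemma~\ref{ent}, $\cK_0(\sigma,\tau)\geq\int_0^\tau\!\int hq\,d\nu\,dt-C\epsilon$. Average over $\sigma$, divide by $\tau$, and use Eqs.~(\ref{chord}) and (\ref{lim}). This gives $\mm_{\omega_0}(h_0)\leq\cK$. The same argument at $t=1$ completes (1).

For (2), put $E(\sigma)=\tau^{-1}\int_0^\tau(e(\sigma,1-t)-e(\sigma,t))dt\geq0$. Then $E(0)\leq\epsilon$ and
\[\tau E'(\sigma)=\cK_1(\sigma,1)-\cK_1(\sigma,1-\tau)-\cK_0(\sigma,\tau)+\cK_0(\sigma,0).\]
Eqs.~(\ref{ends}) and (\ref{low}) give $E(\sigma)\leq\epsilon+4\epsilon/\tau+Cr\to0$. This is the first equality. By Lemma~\ref{pot}, $\partial_t\int h\ell\,d\nu=\int c\ell\,d\nu$, which is bounded in absolute value by $C\partial_te$. The second equality follows from this and Eq.~(\ref{lim}).

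Finally $\partial_t\gamma=-d\iota_{Y_h}\gamma$. By Lemma~\ref{mono} and the Cauchy-Schwarz inequality, (3) holds for the pair $\gamma_t(\sigma)$, $\gamma_{1-t}(\sigma)$ and their Hamiltonians. Average over $R_0$ and use Eq.~(\ref{lim}).
\end{proof}

\subsection{Structures of constant scalar curvature}

\begin{theorem}\label{min}
Let $(M,J)$ be a compact K\"ahler manifold and $\omega_0$ a cscGK structure on it. Then the Mabuchi form is exact on the GK class of $\omega_0$, and its primitive attains its minimum at $\omega_0$.
\end{theorem}
\begin{proof}
We have $\mm_{\omega_0}=0$. By Prop.~\ref{convex}(1), the integral of $\mm$ along any path starting at $\omega_0$ is nonnegative. Applying this to a loop and to its reverse shows that all periods vanish.
\end{proof}

Let $\mathcal X\to\mathbb P^1$ be a compactified test configuration for $M$ with smooth total space, trivial near $\infty$. Let $\Omega$ be an $S^1$-invariant GK structure on $\mathcal X$ whose Poisson tensor is the $\mathbb C^*$-invariant extension of $\Pi$ tangent to the fibers. We call $(\mathcal X,\Omega)$ a \emph{smooth GK test configuration}. Up to a positive factor, its Donaldson-Futaki invariant is
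\[\mathrm{DF}=\frac{\bar\kappa}{n+1}[\Omega]^{n+1}+4\pi K_{\mathcal X/\mathbb P^1}\cdot[\Omega]^n.\]

\begin{corollary}\label{DF}
If the GK class of the restriction of $\Omega$ to the fiber over $\infty$ contains a cscGK structure, then $\mathrm{DF}\geq0$.
\end{corollary}
\begin{proof}
Over $\mathbb C^*$, $\Omega$ has the form (\ref{Om}), with the central fiber at $t=+\infty$. Let $\cK(t)$ be the Mabuchi energy of $\omega_t$. Choose a smooth invariant metric on $K^{-1}_{\mathcal X/\mathbb P^1}$, with local weights $\phi$ and curvature $R=\I\partial\bar\partial\phi$. Then $u=\log\det H+\phi$ is a global function. It is bounded above, since the fiberwise $\det H$ equals $A^{0\bar0}$ times the determinant of $H$ on $\mathcal X$.

We have $D_t\bar D_t\phi=2R(\xi,J\xi)-2\phi_iD^ic$. So Eqs.~(\ref{CT}), (\ref{second}) and (\ref{hess}) give
\[\Big(\cK-\int u\,d\nu\Big)''=\int\big(\bar\kappa c-2cA^{i\bar j}\phi_{i\bar j}-2R(\xi,J\xi)\big)d\nu.\]
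The integral of the right side over $t\in\mathbb R$ is a positive multiple of $\mathrm{DF}$. The slope of $\cK-\int u\,d\nu$ tends to $0$ at $-\infty$. By Thm.~\ref{min} this function is bounded below, so its slope at $+\infty$ is nonnegative.
\end{proof}

\emph{Remark}. This is a step toward the necessity of Poisson K-polystability conjectured in \cite{APS}. Singular total spaces and the case of equality are not treated here.

\subsection{Extremal structures}
A GK structure is \emph{extremal} if $V=X_\kappa$ is holomorphic. We call $V$ its extremal field. Two facts are quoted from \cite[Thms.~1.2 and 1.3]{ASU2}. First, an extremal structure is invariant under a maximal compact torus of the reduced Poisson automorphism group which contains the flow of $V$. Second, among structures with given $\Pi$ and $[\omega]$, this torus determines $V$. Since maximal tori are conjugate, two extremal structures in a class have the same extremal field after one of them is moved by an element of $\mathrm{Aut}_0(J,\Pi)$.

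Let $\mathbb T$ be the closure of the flow of $V$, and take $\chi$ to be $\mathbb T$-invariant. For a $\mathbb T$-invariant $\omega$, let $\mathfrak k_\omega$ be the finite-dimensional space of invariant real functions $u$ of mean zero with $X_u$ holomorphic.

\begin{lemma}\label{balance}
Let $\omega$ be $\mathbb T$-invariant, and replace $\chi$ by any sufficiently large multiple. Then there is an element of $\mathrm{Aut}_0(J,\Pi)$ commuting with $\mathbb T$ which moves $\omega$ to a structure $\omega'$ with $\int v\mu_{\omega'}=0$ for all $v\in\mathfrak k_{\omega'}$.
\end{lemma}
\begin{proof}
For $u\in\mathfrak k_\omega$, let $\varphi^u_t$ be the flow of $Y_u$. It consists of Poisson automorphisms commuting with $\mathbb T$. The path $\omega^u_t=(\varphi^u_t)_*\omega$ has Hamiltonian $u_t=u\circ\varphi^u_{-t}$, and $c=0$. By Lemma~\ref{mono} the bounded function $j_u(t)=\int u_t\mu_{\omega^u_t}$ is nondecreasing, and $\|du_t\|_{L^1}\to0$ along a sequence $t\to\infty$. The functions $u_t$ increase with $t$. Their limit is therefore almost everywhere equal to a constant, which is at least $\max u$. Hence
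\[\lim_{t\to\infty}j_u(t)\geq\max u\int\chi^n+\min u\int\omega\wedge\chi^{n-1}.\]
On $\mathfrak k_\omega$ the quantities $\max u$ and $-\min u$ are comparable. So for large $\chi$ this limit is positive for all $u\neq0$. By compactness and monotonicity there is $t_0$ with $j_u(t_0)>0$ for all $u$ in the unit sphere.

Define a continuous map $S:\mathfrak k_\omega\to\mathfrak k_\omega^*$ by $S(u)(v)=\int(v\circ\varphi^u_{-1})\,\mu_{\omega^u_1}$. For $u$ in the unit sphere, $S(t_0u)(u)=j_u(t_0)>0$. By Brouwer's theorem $S$ has a zero $u$, and we take $\omega'=\omega^u_1$.
\end{proof}

\begin{theorem}\label{unique}
Let $(M,J)$ be a compact K\"ahler manifold and $\Pi$ a holomorphic Poisson tensor on it. Any two extremal GK structures of symplectic type in the same GK class with tensor $\Pi$ are related by an element of $\mathrm{Aut}_0(J,\Pi)$.
\end{theorem}
\begin{proof}
Call them $\omega_0$ and $\omega_1$. We may assume that they have the same extremal field $V$, so that $\kappa_i=\bar\kappa+\ell_i$. We may also assume that both satisfy the conclusion of Lemma~\ref{balance}, for the same $\chi$. We claim that $\omega_0=\omega_1$.

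Put $\Theta_\omega=\mu_\omega/\nu-\int\mu_\omega$. The function $\Theta_{\omega_i}$ is $\mathbb T$-invariant and orthogonal to $\mathbb R\oplus\mathfrak k_{\omega_i}$. By the properties of $\mathbb L$ in \S~\ref{flow}, there is an invariant function $u_i$ with $\mathbb Lu_i=-\Theta_{\omega_i}$.

Let $\omega_i^s$ be the short invariant path starting at $\omega_i$ with Hamiltonian $u_i$. Along it $\ell$ is real, and $D_s\ell=0$ gives $\nabla_s\ell=0$. Therefore, at $\omega_i^s$,
\[\bar\kappa+\ell-\kappa=-s\,\Theta_{\omega^s_i}+O(s^2)\]
uniformly on $M$.

Join $\omega_0^s$ to $\omega_1^s$ through $\omega_0$ and $\omega_1$, and apply Prop.~\ref{convex}. The functions $h_0,h_1$ are bounded independently of $s$. By (1) and (2) of that proposition,
\[0\leq\mm_{\omega^s_1}(h_1)-\mm_{\omega^s_0}(h_0)=-s\Big(\int h_1\mu_{\omega_1^s}-\int h_0\mu_{\omega_0^s}\Big)+O(s^2).\]
For $s>0$ the expression in parentheses is thus at most $Cs$. By (3),
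\[\Big|\int(\omega_1^s-\omega_0^s)\wedge\varphi\Big|^2\leq Cs\,\sup|d\varphi|^2\]
for every $\varphi$. Letting $s\to0$ gives $\omega_0=\omega_1$.
\end{proof}

\end{document}
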